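\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{question}[prop]{Question}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Special groups and nonarchimedean lattices]{Special groups and lattices over nonarchimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec:Intro}

Fisher, Larsen, Spatzier and Stover \cite{FLSS} raised three problems about a closed hyperbolic surface group. Does it act properly on a locally compact Euclidean building? Is it linear over a global field of positive characteristic? Does it occur in lattices of higher rank buildings? These are instances of two general questions, which are the subject of this paper.

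\begin{question}\label{q:Which}
Which groups are isomorphic to discrete subgroups of $\SL_d(k)$, for $k$ a nonarchimedean local field? Which groups embed in $\SL_d(\FF_p[t])$?
\end{question}

\begin{question}\label{q:Lattice}
Which groups occur in \emph{every} lattice of sufficiently large rank?
\end{question}

We show that the answers include all of the groups produced by the theory of special cube complexes. Call a group \emph{virtually special} if it has a finite index subgroup that embeds in a finitely generated right-angled Artin group. Call it \emph{virtually compact special} if it has a finite index subgroup that is the fundamental group of a compact special cube complex \cite{HW1}. The first class contains all finitely generated Coxeter groups \cite{HW2}. The second contains all cubulated hyperbolic groups, among them the fundamental groups of closed hyperbolic $3$-manifolds \cite{Agol}. It also contains limit groups and one-relator groups with torsion \cite{Wise}, and closed hyperbolic manifold groups of every dimension \cite{BHW}.

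A finitely generated subgroup of a semisimple group over a nonarchimedean local field is \emph{undistorted} if its orbit maps to the Bruhat--Tits building are quasi-isometric embeddings. Our main result concerns Question \ref{q:Lattice}.

\begin{thm}\label{thm:Lattices}
Let $k$ be a nonarchimedean local field of any characteristic, and let $n\ge1$. Let $G$ be an adjoint, absolutely simple $k$-group of $k$-rank at least $2\cdot 3^n+3$ that is not of type $\mathsf A$. Then every lattice in $G(k)$ contains an undistorted copy of every right-angled Artin group on $n$ generators.
\end{thm}

\begin{cor}\label{cor:Lattices}
For every virtually special group $\Gamma$ there are an integer $r$ and a finite index subgroup $\Gamma_0<\Gamma$ such that $\Gamma_0$ embeds in every lattice of every adjoint, absolutely simple group of rank at least $r$, not of type $\mathsf A$, over every nonarchimedean local field.
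\end{cor}

For example, any given closed hyperbolic $3$-manifold has a finite cover whose fundamental group lies in all of these lattices. Theorem \ref{thm:Lattices} is false in type $\mathsf A$, in arbitrarily large rank; see the end of \S\ref{sec:Lattices}. For Question \ref{q:Which} there is no need to pass to a subgroup.

\begin{thm}\label{thm:Special}
For every virtually special group $\Gamma$ there is an integer $d$ such that $\Gamma$ is isomorphic to
\begin{enumerate}
\item[(a)] a discrete subgroup of $\SL_d(k)$, for every nonarchimedean local field $k$;
\item[(b)] a subgroup of $\SL_d(\FF_p[t])$, for every prime $p$;
\item[(c)] a subgroup of a cocompact lattice in $\SO(f)(\QQ_p)$, for every prime $p$, where $f$ is a rational quadratic form in $d$ variables depending on $p$.
\end{enumerate}
If $\Gamma$ is virtually compact special, these subgroups can be taken to be undistorted.
\end{thm}

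By (b) and (c), $\Gamma$ embeds in $\SL_d(K)$ for every field $K$ that is not algebraic over a finite field. This is best possible when $\Gamma$ is finitely generated and infinite. For surface groups, \cite{FLSS} obtained linearity over fields of characteristic $p\ge 5$ and transcendence degree at least two, and Button \cite{Button} gave explicit embeddings in $\SL_2(\FF_p(x,y))$ for all $p$.

Discreteness also survives deformation. Distances in a cube complex are measured in its $1$-skeleton.

\begin{thm}\label{thm:Stable}
Let $\Gamma$ act properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex $X$ with base vertex $o$. Suppose that a finite index subgroup acts freely with special quotient, as is always the case when $\Gamma$ is hyperbolic \cite{Agol}. Then there is an integer $d$ with the following property. For every nonarchimedean local field $k$ there are a norm on $k^d$, a number $\tau>1$, and a nonempty open set $U\subset\Hom(\Gamma,\SL_d(k))$ such that every $\rho\in U$ is faithful and satisfies
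\[
\|\rho(\gamma)\|=\tau^{\dist(o,\gamma o)}\qquad\text{for all }\gamma\in\Gamma.
\]
\end{thm}

All three theorems come from one construction, which applies to arbitrary graph products.

\begin{thm}\label{thm:GraphProducts}
Let $k$ be a nonarchimedean local field, and let $\Gamma$ be a graph product, over a graph with $n$ vertices, of discrete subgroups $\Gamma_u<\SL_m(k)$. Then $\Gamma$ is isomorphic to a discrete subgroup of $\SL_d(k)$, where $d$ depends only on $m$ and $n$. This subgroup is undistorted if each $\Gamma_u$ is finitely generated and undistorted. It lies in $\SL_d(\FF_q[t])$ if $k=\FF_q((t^{-1}))$ and each $\Gamma_u$ lies in $\SL_m(\FF_q[t])$.
\end{thm}

The method is as follows. A classical way to prove that a representation is faithful is to show that the matrix of a reduced word has a nonzero leading coefficient in some parameter; see Shalen \cite{Shalen}. When there are commutation relations, this coefficient is typically a sum of many terms. Cancellation is usually prevented by positivity or by adding independent variables, and neither is available over a finite residue field. We arrange instead that the leading coefficient is a single product. The representation space has one tensor factor for each vertex of the graph. An element of a vertex group acts on its own factor, and its leading term applies a projection of rank one to the factor of each vertex not adjacent to it. Along a reduced word, these projections separate consecutive letters from the same vertex group. The ultrametric inequality then computes the norm of the word exactly. Tensor products padded with rank one projections are familiar from models of Boolean independence in noncommutative probability \cite{Lenczewski}. A related device, with subsets of a product of Cantor sets in place of projections, was used by Belk, Bleak and Matucci \cite{BBM}.

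We now describe the closest earlier work. Douba, Kubrak and Tsouvalas \cite{DKT} found an undistorted copy of $\ZZ^2*\ZZ$ in every lattice of $\SL_3(k)$. Free products of discrete groups, which correspond to a graph without edges in Theorem \ref{thm:GraphProducts}, are treated by Tsouvalas \cite{Tsouvalas} in the nonarchimedean setting and by Danciger, Gu\'eritaud and Kassel \cite{DGK} over the reals. What is new here is the treatment of commutation relations. Linearity of graph products was studied by Hsu and Wise \cite{HsuWise}. Berlai and de la Nuez Gonz\'alez \cite{BN} proved it in general after adjoining finitely many variables to the ring of coefficients. Over the reals, Douba \cite{Douba} placed right-angled Coxeter groups in some cocompact arithmetic lattices. Douba, Fl\'echelles, Weisman and Zhu \cite{DFWZ} showed that cubulated hyperbolic groups have Anosov representations. As observed in \cite{FLSS}, Anosov representations of surface groups cannot exist over $k$, where flag varieties are totally disconnected. Theorem \ref{thm:Stable} shows that two of their main features, undistorted orbits and openness, are available over $k$ nonetheless.

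Our dimensions are large. In particular, we do not decide the question of \cite{FLSS} whether a surface group embeds in $\PGL_2(K)$ for a global field $K$ of positive characteristic, and we prove nothing about products of trees. See \cite{BFMvL} for the relation between these problems and the Greenberg--Shalom hypothesis.

The paper is organized as follows. The construction and the proof of Theorem \ref{thm:GraphProducts} are in \S\ref{sec:Graph}. In \S\ref{sec:Artin} we specialize to right-angled Artin groups and prove Theorem \ref{thm:Stable}. In \S\ref{sec:Global} we carry out the construction over global fields and deduce Theorem \ref{thm:Special}. Theorem \ref{thm:Lattices} is proved in \S\ref{sec:Lattices}.

\section{Generalities on graph products}\label{sec:Graph}

Throughout, $k$ is a nonarchimedean local field. A \emph{norm} on a finite dimensional $k$-vector space is a function $z\mapsto\max_i|z_i|$, where the $z_i$ are the coordinates in some basis. Equivalently, it is an ultrametric norm with values in $|k|$. The norm of an operator is the largest absolute value of an entry of its matrix in that basis. We norm a tensor product using the product basis, so that $\|B\otimes B'\|=\|B\|\,\|B'\|$ for all operators $B,B'$. A representation $\rho$ of a finitely generated group into $\SL_d(k)$ is undistorted exactly when there is a $C>0$ with
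\[
\log\|\rho(\gamma)\|\ge C^{-1}|\gamma|-C
\]
for all $\gamma$, where $|\gamma|$ denotes word length. The same criterion applies to a semisimple group after a closed embedding in some $\SL_d$.

Let $\Theta$ be a simplicial graph with $n$ vertices, with a group $\Gamma_u$ attached to each vertex $u$. The \emph{graph product} $\Gamma_\Theta$ is the quotient of the free product of the $\Gamma_u$ in which $\Gamma_u$ and $\Gamma_w$ commute whenever $u$ and $w$ are adjacent. Call two vertices \emph{distant} if they are distinct and not adjacent. A word $\gamma_1\cdots\gamma_\ell$ with $\gamma_i\in\Gamma_{u_i}\smallsetminus\{1\}$ is \emph{reduced} if, between any two letters from the same $\Gamma_u$, there is a letter from some $\Gamma_w$ with $w$ distant from $u$. A word that is not reduced can be shortened by merging two letters, so every element is represented by a reduced word.

Let $\sigma$ be a representation of a group on a normed space $E$, and let $R$ be an idempotent operator of rank one on $E$. We call the pair $(\sigma,R)$ \emph{tight} if $\|R\|=1$ and
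\begin{equation}\label{eq:Tight}
\|R(\sigma(\gamma)-1)R\|=\|\sigma(\gamma)-1\|>1\qquad\text{for all }\gamma\ne1.
\end{equation}

Suppose that we are given a tight pair $(\sigma_u,R_u)$ for each $\Gamma_u$, acting on a space $E_u$. Put $V=\bigotimes_uE_u$. For $\gamma\in\Gamma_u$ define operators on $V$ by
\begin{equation}\label{eq:Rep}
\rho(\gamma)=1+D(\gamma),\qquad D(\gamma)=\bigotimes_wD_w(\gamma),
\end{equation}
where
\[
D_w(\gamma)=\begin{cases}
\sigma_u(\gamma)-1&\text{if }w=u,\\
1&\text{if $w$ is adjacent to $u$},\\
R_w&\text{if $w$ is distant from $u$}.
\end{cases}
\]
In other words, let $\Pi_u$ be the idempotent $\bigotimes_{w\ne u}D_w(\gamma)$ on $\bigotimes_{w\ne u}E_w$, which does not depend on $\gamma$. Then
\begin{equation}\label{eq:Block}
\rho(\gamma)=\sigma_u(\gamma)\otimes\Pi_u+1\otimes(1-\Pi_u).
\end{equation}

\begin{prop}\label{prop:Product}
Formula \eqref{eq:Rep} defines a representation $\rho$ of $\Gamma_\Theta$, which has determinant one if every $\sigma_u$ does. For every reduced word,
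\begin{equation}\label{eq:Product}
\|\rho(\gamma_1\cdots\gamma_\ell)\|=\prod_{i=1}^\ell\|\sigma_{u_i}(\gamma_i)-1\|.
\end{equation}
In particular, $\rho$ is faithful and has discrete image.
\end{prop}

\begin{proof}
By \eqref{eq:Block}, the restriction of $\rho$ to $\Gamma_u$ is a direct sum of copies of $\sigma_u$ and of the trivial representation. Let $\gamma\in\Gamma_u$ and $\gamma'\in\Gamma_{u'}$ with $u,u'$ adjacent. If $w\in\{u,u'\}$, one of $D_w(\gamma)$ and $D_w(\gamma')$ is the identity. For any other $w$, both lie in $\{1,R_w\}$. Hence $D(\gamma)$ and $D(\gamma')$ commute, and the first assertion follows.

Now take a reduced word, and write $b_i=\|\sigma_{u_i}(\gamma_i)-1\|=\|D(\gamma_i)\|$. Expand
\begin{equation}\label{eq:Expand}
\rho(\gamma_1\cdots\gamma_\ell)=\sum_{I\subset\{1,\dots,\ell\}}\ \prod_{i\in I}D(\gamma_i),
\end{equation}
with each product taken in increasing order. The term indexed by $I$ has norm at most $\prod_{i\in I}b_i$. Since every $b_i>1$, this is strictly less than $b_1\cdots b_\ell$ when $I$ is a proper subset.

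The remaining term is $\bigotimes_wP_w$, where $P_w=D_w(\gamma_1)\cdots D_w(\gamma_\ell)$. After identities are deleted, $P_w$ is a product of copies of $R_w$ and of the operators $B_i=\sigma_w(\gamma_i)-1$ with $u_i=w$. Because the word is reduced, any two of the $B_i$ are separated by at least one copy of $R_w$. Since $R_w$ has rank one, $R_wB_iR_w=c_iR_w$ for a scalar $c_i$, and $|c_i|=b_i$ by \eqref{eq:Tight}. Therefore
\[
R_wP_wR_w=\Big(\prod_{u_i=w}c_i\Big)R_w,
\]
which gives $\|P_w\|\ge\prod_{u_i=w}b_i$. So the remaining term of \eqref{eq:Expand} has norm exactly $b_1\cdots b_\ell$, and \eqref{eq:Product} follows from the ultrametric inequality.

In particular $\|\rho(\gamma)\|>1$ for every $\gamma\ne1$. Thus no nontrivial element maps into the open subgroup of $\GL(V)$ that preserves the norm.
\end{proof}

To apply this we need tight pairs. They come from a polynomial with no nontrivial zero over $k$, which plays the role of a sum of squares. Fix $t\in k$ such that $|t|$ is the smallest absolute value greater than $1$. When $k=\FF_q((t^{-1}))$ we take $t$ to be the given variable.

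\begin{lem}\label{lem:Tight}
Let $\Gamma<\SL_m(k)$ be discrete. Then $\Gamma$ has a tight pair $(\sigma,R)$ of dimension $(m^2+1)^{m^2}$ such that $\det\sigma=1$ and such that, for $\gamma\ne1$, the number \eqref{eq:Tight} is at least $\|\gamma\|$. In a suitable basis, the entries of $R$ lie in $\ZZ[t]$, and those of $\sigma(\gamma)$ are integer polynomials in the entries of $\gamma$.
\end{lem}

\begin{proof}
Put $e=m^2$. Let $\Gamma$ act on $k\oplus M_m(k)$ by $\gamma(s,Y)=(s,\gamma Y)$, and let $\sigma$ be the resulting representation on $E=(k\oplus M_m(k))^{\otimes e}$. Write $\|\cdot\|$ for the norms given by the standard bases. Let $\lambda(s,Y)=s$, and let $\lambda_0,\dots,\lambda_{e-1}$ be the linear forms giving the entries of $Y-sI$. Define a vector and two linear forms on $E$ by
\[
x=(1,I)^{\otimes e},\qquad\xi=\lambda^{\otimes e},\qquad\eta=\sum_{j=0}^{e-1}t^j\lambda_j^{\otimes e}.
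\]
Then $\|x\|=1$, $\xi(x)=1$, $\eta(x)=0$ and $\|\eta\|\ge1$, and $\xi$ is $\Gamma$-invariant.

Since $\Gamma$ is discrete, there is a $\delta\in(0,1]$ with $\|\gamma-I\|\ge\delta\|\gamma\|$ for all $\gamma\ne1$. Fix such a $\gamma$ and put $B=\sigma(\gamma)-1$, so that $\|B\|\le\|\gamma\|^e$. We have
\[
\eta(Bx)=\sum_{j=0}^{e-1}t^j\lambda_j(1,\gamma)^e.
\]
The nonzero terms of this sum have valuations that are distinct modulo $e$, so they cannot cancel. Thus
\begin{equation}\label{eq:Lower}
b:=|\eta(Bx)|\ge\|\gamma-I\|^e\ge\delta^e\|\gamma\|^e\ge\delta^e\|B\|.
\end{equation}

Choose a power $a$ of $t$ with $|a|\,\delta^e>\|\eta\|$. Define a new norm on $E$, and an operator $R$, by
\begin{align*}
\|z\|'&=\max\big\{|\xi(z)|,\ |a|\,\|z-\xi(z)x\|,\ |a|^2|\eta(z)|\big\},\\
Rz&=\big(\xi(z)+a^2\eta(z)\big)x.
\end{align*}
Then $\|x\|'=1$, and $R$ is an idempotent of rank one with $\|R\|'=1$. Since $\xi\circ B=0$, we have $RBR=a^2\eta(Bx)R$. Hence $\|RBR\|'=|a|^2b$, and by \eqref{eq:Lower} this exceeds $\|\gamma\|^e\ge1$.

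It remains to show that $\|B\|'\le|a|^2b$. If $\|z\|'\le1$, then $z=\alpha x+z_1$ with $|\alpha|\le1$ and $\|z_1\|\le|a|^{-1}$. In particular $\|z\|\le1$. Using $\xi(Bz)=0$, we obtain
\[
\|Bz\|'=\max\big\{|a|\,\|Bz\|,\ |a|^2|\eta(Bz)|\big\}\le\max\big\{|a|^2b,\ |a|\,\|\eta\|\,\|B\|\big\}.
\]
The right side is $|a|^2b$, by \eqref{eq:Lower} and the choice of $a$. So $(\sigma,R)$ is tight for the new norm. The assertion about entries holds in the standard basis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GraphProducts}]
Apply Lemma \ref{lem:Tight} to each $\Gamma_u$, and then Proposition \ref{prop:Product}. This gives a discrete and faithful representation $\rho$ into $\SL_d(k)$ with $d=(m^2+1)^{m^2n}$. The assertion about $\FF_q[t]$ follows from \eqref{eq:Rep} and the last sentence of the lemma.

Suppose that each $\Gamma_u$ is undistorted. For $\gamma\in\Gamma_u\smallsetminus\{1\}$, the number $\log\|\sigma_u(\gamma)-1\|$ is at least $\log|t|$ and at least $\log\|\gamma\|$. It is therefore at least $\varepsilon|\gamma|$ for some fixed $\varepsilon>0$. By \eqref{eq:Product}, $\log\|\rho(\gamma)\|\ge\varepsilon|\gamma|$ for all $\gamma\in\Gamma$, where we use the union of the generating sets of the $\Gamma_u$.
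\end{proof}

\section{Right-angled Artin groups and cube complexes}\label{sec:Artin}

The right-angled Artin group $A_\Theta$ is the graph product of infinite cyclic groups $\langle a_u\rangle$. For an infinite cyclic group $\langle a\rangle$ there is a tight pair of dimension three. For any $t\in k$ with $|t|>1$, put
\begin{equation}\label{eq:Model}
\sigma_t(a)=\begin{pmatrix}t&&\\&1&\\&&t^{-1}\end{pmatrix},\qquad
R_0=\begin{pmatrix}1\\1\\1\end{pmatrix}\begin{pmatrix}1&-1&1\end{pmatrix},
\end{equation}
and give $k^3$ its standard norm.

\begin{lem}\label{lem:Artin}
Let $R$ be an idempotent of rank one with $\|R-R_0\|<1$. Then $(\sigma_t,R)$ is tight. If this pair is used at every vertex, the resulting representation $\rho\colon A_\Theta\to\SL_{3^n}(k)$ satisfies
\[
\|\rho(\gamma)\|=|t|^{|\gamma|}\qquad\text{for all }\gamma\in A_\Theta,
\]
where $|\gamma|$ is word length in the generators $a_u$.
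\end{lem}

\begin{proof}
Let $j\ne0$ and $B=\sigma_t(a^j)-1$. Then $\|B\|=|t|^{|j|}$, and
\[
R_0BR_0=(t^j-2+t^{-j})R_0
\]
has the same norm. Since $\|R\|=1$ and $\|RBR-R_0BR_0\|<\|B\|$, the pair $(\sigma_t,R)$ is tight. If $\gamma$ is represented by the reduced word $a_{u_1}^{j_1}\cdots a_{u_\ell}^{j_\ell}$, then \eqref{eq:Product} gives $\|\rho(\gamma)\|=|t|^{\sum|j_i|}\ge|t|^{|\gamma|}$. The opposite inequality holds because each $\rho(a_u^{\pm1})$ has norm $|t|$.
\end{proof}

We will use the following theorem of Haglund and Wise \cite{HW1}. After passing to a finite cover, a compact special cube complex $\Gamma_0\backslash X$ admits a local isometry to the Salvetti complex of some $A_\Theta$. This embeds $\Gamma_0$ in $A_\Theta$, and it embeds $X$ as a convex subcomplex of the universal cover of the Salvetti complex. So there is a $\Gamma_0$-equivariant map $\iota$ from the vertices of $X$ to $A_\Theta$ with
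\begin{equation}\label{eq:Convex}
|\iota(p)^{-1}\iota(q)|=\dist(p,q).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:Stable}]
Choose a finite index subgroup $\Gamma_0<\Gamma$ and a map $\iota$ as above. Let $\rho_0$ be a representation of $A_\Theta$ on $V_0=k^{3^n}$ given by Lemma \ref{lem:Artin}, and put $\tau=|t|$. For each vertex $p$ of $X$, define a norm on $V_0$ by $\|z\|_p=\|\rho_0(\iota(p))^{-1}z\|$. By \eqref{eq:Convex} and Lemma \ref{lem:Artin},
\begin{equation}\label{eq:Norms}
\|\gamma z\|_{\gamma p}=\|z\|_p,\qquad\sup_{z\ne0}\frac{\|z\|_p}{\|z\|_q}=\tau^{\dist(p,q)}
\end{equation}
for all $\gamma\in\Gamma_0$ and all vertices $p,q$.

We first extend this structure to $\Gamma$. The induced representation acts by right translation on the space of functions $\phi\colon\Gamma\to V_0$ such that $\phi(hg)=\rho_0(h)\phi(g)$ for $h\in\Gamma_0$. Put
\[
\|\phi\|_p=\max_{g\in\Gamma_0\backslash\Gamma}\|\phi(g)\|_{gp}.
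\]
These norms satisfy \eqref{eq:Norms} for all $\gamma\in\Gamma$, since $\Gamma$ acts on $X$ by isometries. The induced representation is faithful, and its determinant takes values in $\{\pm1\}$. Add a line on which $\Gamma$ acts by this determinant, give the line a norm independent of $p$, and use the maximum norm on the direct sum. We obtain a faithful representation $\rho_1\colon\Gamma\to\SL_d(k)$, with $d=3^n[\Gamma:\Gamma_0]+1$, and norms on $k^d$ that still satisfy \eqref{eq:Norms}.

Let $p_1=o,p_2,\dots,p_s$ represent the orbits of vertices. For an operator $B$, write $\|B\|_{ij}=\sup_{z\neq0}\|Bz\|_{p_i}/\|z\|_{p_j}$. Then $\|BB'\|_{il}\le\|B\|_{ij}\|B'\|_{jl}$, and \eqref{eq:Norms} gives
\[
\|\rho_1(\gamma)\|_{ij}=\tau^{\dist(p_i,\gamma p_j)}.
\]
Let $U$ be the set of $\rho\in\Hom(\Gamma,\SL_d(k))$ that are injective on the stabilizer of $o$ and satisfy
\begin{equation}\label{eq:Close}
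\|\rho(\gamma)-\rho_1(\gamma)\|_{ij}<\tau^{\dist(p_i,\gamma p_j)}
\end{equation}
whenever $\dist(p_i,\gamma p_j)\le1$. The action is proper and cocompact, so these are finitely many open conditions. They hold for $\rho_1$.

We claim that if $\rho\in U$, then \eqref{eq:Close} holds for all $\gamma$, $i$ and $j$. We use induction on $\dist(p_i,\gamma p_j)$. If this distance is at least $2$, choose an interior vertex $\alpha p_l$ of a geodesic from $p_i$ to $\gamma p_j$, and put $\beta=\alpha^{-1}\gamma$. Then
\[
\rho(\gamma)-\rho_1(\gamma)=\big(\rho(\alpha)-\rho_1(\alpha)\big)\rho(\beta)+\rho_1(\alpha)\big(\rho(\beta)-\rho_1(\beta)\big).
\]
By induction, \eqref{eq:Close} holds for $(\alpha,i,l)$ and for $(\beta,l,j)$. In particular $\|\rho(\beta)\|_{lj}=\|\rho_1(\beta)\|_{lj}$. So both terms on the right have norm less than
\[
\tau^{\dist(p_i,\alpha p_l)+\dist(p_l,\beta p_j)}=\tau^{\dist(p_i,\gamma p_j)},
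\]
which proves the claim.

Taking $i=j=1$, we get $\|\rho(\gamma)\|_{11}=\tau^{\dist(o,\gamma o)}$ for all $\gamma$. The kernel of $\rho$ therefore fixes $o$, and so it is trivial.
\end{proof}

\medskip
\noindent
\textbf{Remark.} In the representation of Lemma \ref{lem:Artin}, the generators adjacent to $u$ act as the identity on the tensor factor $E_u$. Every singular value of a word in these generators is therefore repeated. So along hyperplanes there is no gap between the first two singular values, as an Anosov condition would require. Over $k$, no gap is needed for stability, since the errors in \eqref{eq:Close} do not accumulate.

\section{The proof of Theorem \ref{thm:Special}}\label{sec:Global}

Let $F$ be a global field and $\nu$ a nonarchimedean place of $F$, and put $k=F_\nu$. Let $\cO$ be the ring of elements of $F$ that are integral at every nonarchimedean place other than $\nu$. If $F$ is a number field, we assume that it is totally real. Fix a graph $\Theta$ with $n$ vertices.

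\begin{prop}\label{prop:Global}
There are an $F$-subgroup $M\subset\SL_{3^n}$, a homomorphism $\rho\colon A_\Theta\to M(F)$, and an element $t\in k$ with $|t|>1$, with the following properties.
\begin{enumerate}
\item[(i)] In positive characteristic, $M=\SL_{3^n}$. In characteristic zero, $M=\SO(f)$ for a totally positive definite quadratic form $f$ over $F$.
\item[(ii)] In a suitable basis over $k$, $\rho$ is one of the representations of Lemma \ref{lem:Artin}, with parameter $t$.
\item[(iii)] For every nonarchimedean place $\nu'\ne\nu$, each $\rho(a_u)$ generates a relatively compact subgroup of $M(F_{\nu'})$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct a three dimensional $F$-vector space $E$, an element $g\in\SL(E)$, and a rank one idempotent $R$ on $E$. In some basis of $E\otimes k$ we will have $g=\sigma_t(a)$ and $\|R-R_0\|<1$, and the eigenvalues of $g$ will be units at every nonarchimedean place not above $\nu$. Formula \eqref{eq:Rep} then defines $\rho$ over $F$, and (ii) holds. By \eqref{eq:Block}, each $\rho(a_u)$ has the same eigenvalues as $g$, which gives (iii).

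In positive characteristic, use the Riemann--Roch theorem to choose a nonconstant $s\in F$ whose only pole is $\nu$. Let $g\in\SL_3(F)$ have characteristic polynomial $(T-1)(T^2-sT+1)$. Since $|s|>1$, the quadratic factor has roots $t^{\pm1}\in k$ with $|t|=|s|$. At all other places its roots are units. Since $F$ is dense in $k$, the rank one idempotents defined over $F$ are dense among those defined over $k$. So a suitable $R$ exists.

In characteristic zero, use weak approximation to choose a totally imaginary quadratic extension $L/F$ in which $\nu$ splits. Let $\mathfrak p$ be one of the two primes above $\nu$, and identify $L_{\mathfrak p}$ with $k$. Let $\pi$ generate a positive power of $\mathfrak p$, and put $t=\bar\pi/\pi$. Then $t$ has norm one, $|t|>1$, and $t$ is a unit at the primes not above $\nu$. Give $E=L\oplus F$ the totally positive definite form $f_0(z,s)=z\bar z+s^2$, with associated bilinear form $\langle\cdot,\cdot\rangle$. Let $g(z,s)=(tz,s)$, so that $g\in\SO(f_0)(F)$.

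Over $k$, the eigenvectors $e_\pm$ of $g$ for $t^{\pm1}$ are isotropic and orthogonal to $e_0=(0,1)$. Scale them so that $\langle e_+,e_-\rangle=-1$. The vector $x=e_++e_0+e_-$ satisfies $\langle x,x\rangle=-1$, and the orthogonal projection onto $kx$ has matrix $R_0$ in the basis $e_+,e_0,e_-$. Take $R$ to be the orthogonal projection onto a vector of $E$ sufficiently close to $x$. Then each $\Pi_u$ is an orthogonal projection. By \eqref{eq:Block}, $\rho$ preserves $f=f_0^{\otimes n}$, which is totally positive definite.
\end{proof}

\begin{lem}\label{lem:Powers}
Let $M$ be as in Proposition \ref{prop:Global}. Let $H\subset\SL_m$ be a semisimple $F$-group, and let $\varphi\colon M\to H$ be an $F$-homomorphism with finite kernel. Then every subgroup $\Lambda<H(k)$ commensurable with $H(\cO)$ contains an undistorted copy of $A_\Theta$.
\end{lem}

\begin{proof}
Let $h_u=\varphi(\rho(a_u))\in H(F)$. This element is integral at all but finitely many places. At each nonarchimedean place $\nu'\ne\nu$ it generates a relatively compact group, so some positive power of it lies in the open subgroup of integral points of $H(F_{\nu'})$. Hence there is a $j\ge1$ such that $h_u^j\in H(\cO)\cap\Lambda$ for all $u$.

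The assignment $a_u\mapsto\rho(a_u)^j$ defines a representation $\rho_j$ of $A_\Theta$, and $\varphi\circ\rho_j$ takes values in $\Lambda$. By \eqref{eq:Block}, $\rho_j$ is the representation of Lemma \ref{lem:Artin} with parameter $t^j$, so it is undistorted.

A homomorphism of affine algebraic groups with finite kernel is a finite morphism. So each matrix entry of $g\in M$ satisfies a monic equation whose coefficients are polynomials in the entries of $\varphi(g)$. It follows that $\|g\|\le C\|\varphi(g)\|^C$ on $M(k)$ for some $C$. Thus $\varphi\circ\rho_j$ is undistorted. Its kernel is finite, and hence trivial, because $A_\Theta$ is torsion free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Special}]
First let $\Gamma=A_\Theta$. Part (a) is Lemma \ref{lem:Artin}. For (b), apply Theorem \ref{thm:GraphProducts} with every vertex group generated by
\[
\begin{pmatrix}t&-1\\1&0\end{pmatrix}\in\SL_2(\FF_p[t]),
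\]
which is undistorted in $\SL_2(\FF_p((t^{-1})))$. For (c), apply Lemma \ref{lem:Powers} with $F=\QQ$, $\nu=p$ and $H=M=\SO(f)$. Since $f$ is definite, $\SO(f)(\ZZ[1/p])$ is a cocompact lattice in $\SO(f)(\QQ_p)$ \cite[Ch.~5]{PR}. All of these representations are undistorted, and their dimensions depend only on $n$.

In general, let $\Gamma_0<\Gamma$ be a subgroup of finite index $j$ that embeds in $A_\Theta$. Restrict each of the representations above to $\Gamma_0$, induce to $\Gamma$, and add the determinant character, which takes values in $\{\pm1\}$. The result is faithful, has determinant one, and is defined over the same ring. In case (c) it preserves the definite form $f^{\oplus j}\oplus\langle1\rangle$. Its restriction to $\Gamma_0$ has the original representation as a direct summand, so its image is discrete. If $\Gamma$ is virtually compact special, then by \eqref{eq:Convex} we can choose $\Gamma_0$ to be undistorted in $A_\Theta$, and the induced representation is then undistorted. Adding trivial summands makes the three dimensions equal.
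\end{proof}

\section{Lattices of large rank}\label{sec:Lattices}

Let $G$ be as in Theorem \ref{thm:Lattices}, and let $\Lambda<G(k)$ be a lattice. Put $d=3^n$. The absolute rank $N$ of $G$ satisfies
\[
N\ge2d+3\ge9,
\]
so $G$ has type $\mathsf B_N$, $\mathsf C_N$ or $\mathsf D_N$.

We use the arithmeticity theorem of Margulis \cite[Ch.~IX]{Margulis}, which is due to Venkataramana \cite{Venky} in positive characteristic. It provides a global field $F$, a place $\nu$ with $F_\nu\cong k$, and an adjoint, absolutely simple $F$-group $H$ that is isomorphic to $G$ over $k$, such that $\Lambda$ is commensurable with $H(\cO)$. Moreover, $H$ is compact at every archimedean place of $F$. In particular $F$ is totally real if it is a number field. By Lemma \ref{lem:Powers}, it is enough to map the group $M$ of Proposition \ref{prop:Global} to $H$ with finite kernel.

\begin{lem}\label{lem:CharP}
If $F$ has positive characteristic, there is an $F$-homomorphism $\SL_d\to H$ with finite kernel.
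\end{lem}

\begin{proof}
Let $r$ be the $F$-rank of $H$. By the classification of Tits \cite{Tits}, the index of $H$ is described by $r$ and by the degree $e$ of a central division algebra over $F$ of exponent at most two. When $N-re\ge4$, the anisotropic kernel has a simple factor of the same classical type as $H$ and of rank $N-re$. Over a global field, exponent equals index, so $e\le2$. By a theorem of Harder \cite{Harder}, every anisotropic absolutely simple group over a global function field has type $\mathsf A$. Hence $N-re\le3$, and so $r\ge(N-3)/2\ge d$.

The relative root system of $H$ has type $\mathsf B_r$, $\mathsf C_r$, $\mathsf{BC}_r$ or $\mathsf D_r$. By Borel and Tits \cite[Thm.~7.2]{BT}, $H$ contains an $F$-split semisimple subgroup of rank $r$ whose roots are the nonmultipliable relative roots. That subgroup contains a split subgroup of type $\mathsf A_{r-1}$, which is the image of $\SL_r$ under a central isogeny. Now restrict to $\SL_d\subset\SL_r$.
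\end{proof}

\begin{lem}\label{lem:CharZero}
If $F$ is a number field and $f$ is a totally positive definite quadratic form over $F$ in $d$ variables, there is an $F$-homomorphism $\SO(f)\to H$ with finite kernel.
\end{lem}

\begin{proof}
By the classification of classical groups \cite[\S2.3]{PR}, $H$ is the adjoint group of the identity component of the isometry group of a nondegenerate hermitian or skew-hermitian form $h$ over $D$. Here $D$ is either $F$, or a quaternion division algebra over $F$ with its canonical involution. The dimension of $h$ over $D$ is at least $N$.

Since $H$ is compact at the real places, at each of them $h$ is one of the following: a definite quadratic form, a definite hermitian form over the real quaternions, or a skew-hermitian form over $M_2(\mathbb R)$ that is Morita equivalent to a definite quadratic form. Thus $h$ is anisotropic. At each real place it has a sign, which is shared by all of its nonzero subforms.

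We need the following consequence of the local classification and the Hasse principle for these forms \cite[Chs.~6 and 10]{Scharlau}: a form of dimension at least five over $D$ is isotropic if it is isotropic at every real place.

Write $f\cong\langle c_1,\dots,c_d\rangle$ with each $c_i\in F$ totally positive, and let $\mu\in D^\times$ be a value $h(z,z)$. We claim that $\langle c_1\mu,\dots,c_d\mu\rangle$ is an orthogonal summand of $h$. Suppose that $i<d$ and
\[
h\cong\langle c_1\mu,\dots,c_i\mu\rangle\perp h'.
\]
Then $\dim h'\ge N-d+1\ge4$. At each real place, $h'$ and $\langle c_{i+1}\mu\rangle$ both have the sign of $h$. So $h'\perp\langle-c_{i+1}\mu\rangle$ is isotropic at every real place, and hence it is isotropic over $D$. Since $h'$ is anisotropic, it represents $c_{i+1}\mu$. Splitting off the corresponding line proves the claim by induction.

Because $F$ is central in $D$, the group $\SO(f)$ acts by matrices with central entries on this summand and preserves its form. Extend the action trivially to the orthogonal complement. This embeds $\SO(f)$ in the identity component of the isometry group of $h$. Now project to $H$.
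\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lattices} and Corollary \ref{cor:Lattices}]
Let $\Theta$ have $n$ vertices, and let $M$ be the group of Proposition \ref{prop:Global}. Lemma \ref{lem:CharP} or Lemma \ref{lem:CharZero} gives an $F$-homomorphism $M\to H$ with finite kernel. By Lemma \ref{lem:Powers}, $\Lambda$ contains an undistorted copy of $A_\Theta$. For the corollary, choose a finite index subgroup $\Gamma_0$ that embeds in some $A_\Theta$, and take $r=2\cdot3^n+3$.
\end{proof}

\medskip
\noindent
\textbf{Remark.} Type $\mathsf A$ has to be excluded from Theorem \ref{thm:Lattices}. For every prime $\ell$, the group $\PGL_\ell(\FF_q((t)))$ has cocompact lattices contained in $D^\times/F^\times$, where $D$ is a central division algebra of degree $\ell$ over a global field $F$; see \cite{CS}. Every $x\in D\smallsetminus F$ generates a maximal subfield of $D$. So the centralizer of a nontrivial element of $D^\times/F^\times$ is virtually abelian. These lattices therefore do not contain the product of $\ZZ$ with a free group of rank two, which is a right-angled Artin group on three generators. This obstruction does not apply to hyperbolic groups, and we do not know whether Corollary \ref{cor:Lattices} holds in type $\mathsf A$ for the fundamental group of a closed hyperbolic $3$-manifold.

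\end{document}
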